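\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\CP{\mathbb{CP}}
\def\HP{\mathbb{HP}}
\def\e{\epsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[$W$ entropy under surgery]{Log Sobolev inequality and $W$ entropy under surgery, with a universal bound on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu(M)$ be the supremum, over all metrics on a closed manifold $M$, of the infimum of Perelman's $W$ entropy over all functions and all scales. We prove that a surgery of codimension at least three cannot lower $\nu(M)$ below $\min\{\nu(M),\ln 0.615\}$, whatever the dimension. We draw three conclusions for a closed, simply connected manifold $M$ of dimension $n\ge5$ which admits positive scalar curvature. 1. For some metric on $M$, Perelman's Log Sobolev inequality holds at all scales with the Euclidean constant, up to an additive error $1/2$. 2. The Yamabe invariant satisfies $2\pi e\,n-92\le\sigma(M)\le\sigma(S^n)<2\pi e\,n$. 3. There is a Ricci flow on $M$ none of whose blow-up limits is an ALE space with nontrivial group or a non-simply connected shrinking soliton.
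\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to find out how much the topology of a manifold restricts the best constant in Perelman's Log Sobolev inequality. For simply connected manifolds of dimension at least five we obtain a dichotomy. Either no metric satisfies the inequality uniformly at all scales, or some metric satisfies it with a constant within $1/2$ of the Euclidean one. The number $1/2$ depends neither on the manifold nor on its dimension.

The best constant is the $\nu$ entropy of \cite{P}. It does not decrease along the Ricci flow, so its initial value bounds the entropy of every singularity model from below. Cao, Hamilton and Ilmanen \cite{CHI} used this fact to order the shrinking solitons by their Gaussian densities $e^\nu$. A good lower bound excludes many singularities. For instance, $\nu>-\ln2$ excludes all ALE spaces with nontrivial group. See \cite{BW} for a recent use of such bounds in dimension three. It is therefore of interest to know which manifolds carry metrics of large entropy. The standard metrics suggest that few do. For the Fubini-Study metric on $\CP^k$, one has $\nu\to-\infty$ as $k\to\infty$.

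Our starting point is the paper of Q. S. Zhang \cite{Z}. To construct a noncompact manifold on which the $W$ entropy has no extremal, he controlled the best Log Sobolev constant, at one fixed scale, of three dimensional pieces joined by round necks. Here we control it at all scales at once, for all surgeries of codimension at least three, and with an explicit constant.

We now fix the notation and state the result.

\medskip
{\bf Basic assumptions.} Manifolds are smooth and without boundary. They need not be connected or complete unless this is stated. For a Riemannian manifold $(M,g)$ of dimension $n$, $R$ is the scalar curvature and $dg$ is the volume element. A test function is a Lipschitz function with compact support, and $\Vert v\Vert$ is its $L^2$ norm. We write
\[
Q(v)=Q_g(v)=\int_M(4|\nabla v|^2+Rv^2)\,dg .
\]

\begin{definition}
For $\tau>0$ and a test function $v$ with $\Vert v\Vert=1$, the $W$ entropy is
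\[
W(g,v,\tau)=\tau Q(v)-\int_Mv^2\ln v^2\,dg-\frac n2\ln(4\pi\tau)-n .
\]
Its infimum over all such $v$ and $\tau$ is denoted by $\nu(M,g)$, or by $\nu(g)$. For a closed manifold $M$ we put
\[
\nu(M)=\sup_g\nu(M,g).
\]
\end{definition}

The Euclidean Log Sobolev inequality \cite{G} says that $\nu=0$ on $\R^n$. Concentrated Gaussians show that $\nu(g)\le0$ for every metric. Throughout the paper,
\[
\Lambda=\ln 0.615 .
\]

\begin{theorem}\label{thmain}
(a). Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$. Let $M'$ be obtained from $M$ by surgery on an embedded sphere $S^k$ with $n-k\ge3$. For every $\e>0$ there is a metric $g'$ on $M'$, equal to $g$ outside a prescribed neighborhood of the sphere, such that
\[
\nu(M',g')\ge\min\{\nu(M,g),\Lambda\}-\e .
\]
In particular $\nu(M')\ge\min\{\nu(M),\Lambda\}$.

(b). Let $M$ be a closed, simply connected manifold of dimension $n\ge5$. If $M$ admits no metric of positive scalar curvature, then $\nu(M)=-\infty$. Otherwise
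\[
\nu(M)\ge\ln\frac{9}{2e^2}>-\frac12 .
\]
In the latter case $M$ therefore has a metric such that, whenever $\tau>0$ and $\Vert v\Vert=1$,
\[
\int_Mv^2\ln v^2\,dg\le\tau\int_M(4|\nabla v|^2+Rv^2)\,dg-\frac n2\ln(4\pi\tau)-n+\frac12 .
\]
\end{theorem}

By \cite{GL} and \cite{S}, the first alternative in (b) occurs exactly when $M$ is spin and its $\alpha$ invariant is not zero.

Because the bound does not depend on $n$, it determines the Yamabe invariant $\sigma(M)$ of these manifolds up to an absolute additive constant. In Theorem \ref{thyam} we show that
\be\label{introyam}
2\pi e\,n-92\le\sigma(M)\le\sigma(S^n)<2\pi e\,n
\ee
for every $M$ in the second alternative. In the first, $\sigma(M)=0$ by Petean \cite{Pe}.

The closest earlier results concern scalar curvature and the Yamabe invariant. Gromov and Lawson \cite{GL} and Schoen and Yau \cite{SY} proved that positive scalar curvature survives surgeries of codimension at least three. B\"ar and Dahl \cite{BD} controlled the low spectrum of operators such as $-4\Delta+R$ under these surgeries. Extending Kobayashi's theorem on connected sums \cite{K}, Ammann, Dahl and Humbert \cite{ADH1} proved $\sigma(M')\ge\min\{\sigma(M),\Lambda_{n,k}\}$ with constants $\Lambda_{n,k}>0$. They deduced that $\sigma(M)\ge\e_n>0$ for the manifolds in (\ref{introyam}).

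Explicit bounds for these constants were found in \cite{ADH2} and \cite{ADH3}, and in dimensions five and six they are better than ours. A general simply connected manifold, however, requires surgeries of codimension three. For those we know of no explicit bound when $n\ge7$, and of no earlier lower bound for $\sigma(M)/\sigma(S^n)$ which is uniform in $n$. The form of part (a), and its combination with bordism theory, are modeled on \cite{GL} and \cite{ADH1}.

The analytic core of the paper is Lemma \ref{lecone}. A surgery neck which opens slowly looks, at each scale, like a Euclidean space times a cone over a round sphere, and all cone angles occur. We split the energy of a test function on such a cone into a radial and an angular part. If the angular part is large, the Euclidean Log Sobolev inequality gives a good bound. If it is small, the inequality on the round cylinder does. In both cases the loss is bounded independently of the dimension.

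\medskip
{\it Remark.} We do not claim that the constants are optimal. The number $\Lambda$ cannot be raised above $\ln(2/e)=\ln0.735\ldots$. Indeed, $S^2\times S^1$ is obtained from $S^3$ by surgery, and by Perelman's work every Ricci flow on it has a blow-up limit $S^2\times\R$, whose entropy is $\ln(2/e)$. The number $9/(2e^2)=0.609\ldots$ in part (b) is the Gaussian density of $\CP^2$.

\medskip
Sections 2 and 3 contain the proofs of parts (a) and (b). Section 4 treats the Yamabe invariant and the Ricci flow.

\section{Proof of Theorem \ref{thmain} (a), the surgery part}

We use two equivalent forms of a lower bound for $\nu$. First, $\nu(M,g)\ge\kappa$ holds if and only if
\be\label{lsi}
\tau Q(v)\ge\int_Mv^2\ln\frac{v^2}{\Vert v\Vert^2}\,dg+\Big(\kappa+n+\frac n2\ln(4\pi\tau)\Big)\Vert v\Vert^2
\ee
for all test functions $v\ne0$ and all $\tau>0$. Second, suppose $\Vert v\Vert=1$. If $Q(v)\le0$, then $W(g,v,\tau)\to-\infty$ as $\tau\to\infty$. If $Q(v)>0$, then
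\be\label{scalefree}
\inf_{\tau>0}W(g,v,\tau)=\frac n2\ln\frac{Q(v)}{2\pi en}-\int_Mv^2\ln v^2\,dg .
\ee
Clearly $\nu(g)$ is invariant under scaling of $g$, and it does not decrease when $g$ is restricted to an open subset.

Five lemmas precede the proof. The first records some known values.

\begin{lemma}\label{leein}
Let $(X^d,g)$ be closed and connected with $Ric=\lambda g$, $\lambda>0$. Then
\be\label{density}
e^{\nu(g)}=\mathrm{Vol}(X,g)\Big(\frac{\lambda}{2\pi e}\Big)^{d/2}.
\ee
For the standard metrics on $\CP^2$ and $\HP^2$, this number equals $9/(2e^2)=0.609\ldots$ and $512/(15e^4)=0.625\ldots$ respectively. Its value $\Theta_p$ for the round $S^p$, $p\ge2$, satisfies
\[
2/e\le\Theta_p<\sqrt{2/e}.
\]
\end{lemma}

\begin{proof}
On a gradient shrinking soliton, $\nu(g)$ is the value of $W$ at the soliton scale and the soliton potential; see \cite{CHI}, \cite{CN} and \cite[Theorem 1.1]{LW}. In the Einstein case this means that $\tau=1/(2\lambda)$ and $v$ is constant, which gives (\ref{density}).

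For $\CP^2$ we may take $\lambda=6$ and volume $\pi^2/2$. For $\HP^2$ we may take $\lambda=16$ and volume $\pi^4/120$. For $S^p$, put $z=(p-1)/2$ and write $\Gamma(z+1)=\sqrt{2\pi z}\,(z/e)^ze^{b(z)}$. Then (\ref{density}) becomes $\Theta_p=\sqrt{2/e}\,e^{-b(z)}$. The remainder $b$ in Stirling's formula is positive and decreasing, and $\Theta_2=2/e$.
\end{proof}

The next lemma is the key estimate. Let $g_S$ be the metric of the unit sphere $S^p$. The product of $\R^k$ with a cone below is conformal to one of the model spaces of \cite{ADH1}. The idea of estimating such a family from its two extreme members appears, for Yamabe constants, in \cite{ADH3}.

\begin{lemma}\label{lecone}
Let $p\ge2$ and $0<a\le1$. The metric $g_a=dr^2+a^2r^2g_S$ on $(0,\infty)\times S^p$ satisfies $\nu(g_a)\ge\Lambda$.
\end{lemma}

\begin{proof}
Put $m=p+1$. Let $v$ be a test function with $\Vert v\Vert=1$, and write $v=(ar)^{-p/2}w$. Integrals involving $w$ are taken with respect to $dr\,dg_S$, so that $\int w^2=1$. Define
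\[
A_0=4\int w_r^2,\qquad L=\int\frac{w^2}{r^2},\qquad A=A_0-pL,
\]
\[
B=\int\frac{4|\nabla^Sw|^2+p(p-1)w^2}{r^2},\qquad H=-\int w^2\ln w^2+p\int w^2\ln r .
\]
Integration by parts gives
\[
4\int v_r^2\,dg_a=4\int\Big(w_r-\frac{p}{2r}w\Big)^2=A_0+(p^2-2p)L .
\]
The scalar curvature of $g_a$ is $p(p-1)(a^{-2}-1)r^{-2}\ge0$. Hence $Q(v)=A+a^{-2}B>0$, and the quantity in (\ref{scalefree}) equals
\[
F(a)=\frac m2\ln\frac{A+a^{-2}B}{2\pi em}+H+p\ln a .
\]
We keep $w$ fixed and show that $F\ge\Lambda$ on all of $(0,1]$.

Since $g_1$ is the Euclidean metric, $F(1)\ge0$. Also
\[
aF'(a)=\frac{pa^2A-B}{a^2A+B}.
\]
If $pA\le B$, then $F$ is nonincreasing on $(0,1]$, so $F\ge0$ there. We may thus assume $pA>B$. Then
\[
x=\frac{B}{pA}\in(0,1),
\]
and $F$ takes its minimum at $a=\sqrt x$. The minimum is
\be\label{Fmin}
F(\sqrt x)=\frac12\ln\frac{A}{2\pi e}+\frac p2\ln\frac{B}{2\pi ep}+H .
\ee
Set $x_p=\frac{2(p-1)}{5p}$. There are two cases.

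\medskip
{\it Case 1.} $x\ge x_p$.

We compare with Euclidean space. Since $F(1)\ge0$,
\[
F(\sqrt x)\ge F(\sqrt x)-F(1)=\frac p2\ln x+\frac m2\ln\frac{m}{1+px}.
\]
The right hand side has derivative $\frac{p(1-x)}{2x(1+px)}>0$. So it is at least its value at $x_p$, and
\[
e^{F(\sqrt x)}\ge\Big(\frac52\Big)^{1/2}\Big(1-\frac1p\Big)^{p/2}\Big(1+\frac1{2m}\Big)^{-m/2}
\ge\Big(\frac52\Big)^{1/2}\frac12\,e^{-1/4}>0.615 .
\]

\medskip
{\it Case 2.} $x\le x_p$.

We compare with the cylinder. Let $\bar w(r)$ be the $L^2$ norm of $w(r,\cdot)$ on the unit sphere, and let $\tau_1,\tau_2>0$. Apply (\ref{lsi}) on the unit sphere to $w(r,\cdot)$, with $\kappa=\ln\Theta_p$ and $\tau=\tau_2/r^2$. Integration in $r$ yields
\[
\tau_2B+H+\int\bar w^2\ln\bar w^2\,dr\ge\ln\Theta_p+p+\frac p2\ln(4\pi\tau_2).
\]
The Cauchy-Schwarz inequality gives $4\int(\bar w')^2dr\le A_0$. So the Log Sobolev inequality on the line implies
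\[
\tau_1A_0-\int\bar w^2\ln\bar w^2\,dr\ge1+\frac12\ln(4\pi\tau_1).
\]
Add these two inequalities, with $\tau_1=1/(2A_0)$ and $\tau_2=p/(2B)$. The result is
\[
\frac12\ln\frac{A_0}{2\pi e}+\frac p2\ln\frac{B}{2\pi ep}+H\ge\ln\Theta_p .
\]
The left hand side differs from (\ref{Fmin}) only in that $A_0$ replaces $A$. Since $B\ge p(p-1)L$,
\[
\frac{A_0}{A}=1+\frac{pL}{A}\le1+\frac{px}{p-1}\le\frac75 .
\]
Therefore $e^{F(\sqrt x)}\ge\Theta_p\sqrt{5/7}\ge(2/e)\sqrt{5/7}>0.62$.
\end{proof}

The third lemma says that $\nu$ changes little under a perturbation which is small at the local scale $\rho$.

\begin{lemma}\label{lestab}
Given $n$ and $c>0$, there are $\eta_0,C>0$ with the following property. Let $g$ and $g'$ be metrics on an $n$ dimensional manifold which agree outside an open set $U$, and write $dg'=e^\omega dg$. Let $\rho$ be a function on $U$, positive almost everywhere, such that
\be\label{coercive}
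Q_g(v)\ge c\int_U\Big(|\nabla v|^2+\frac{v^2}{\rho^2}\Big)dg
\ee
for all test functions $v$. Suppose that $\eta\le\eta_0$ and that, on $U$,
\be\label{close}
|g'-g|_g+\rho|\nabla\omega|_g+\rho^2|R_{g'}-R_g|\le\eta .
\ee
Then $\nu(g')\ge\nu(g)-C\eta$.
\end{lemma}

\begin{proof}
A normalized test function for $g'$ has the form $v'=e^{-\omega/2}v$, where $v$ is normalized for $g$. By (\ref{close}) and (\ref{coercive}),
\[
Q_{g'}(v')=\int\Big(4\big|dv-\tfrac12v\,d\omega\big|^2_{g'}+R_{g'}v^2\Big)dg\ge(1-C\eta)Q_g(v).
\]
Since $|\omega|\le C\eta$, we also have
\[
\int v'^2\ln v'^2\,dg'=\int v^2(\ln v^2-\omega)\,dg\le\int v^2\ln v^2\,dg+C\eta .
\]
Hence $W(g',v',\tau)\ge W(g,v,(1-C\eta)\tau)+\frac n2\ln(1-C\eta)-C\eta$.
\end{proof}

Next we show that a bundle with small fibers has almost the entropy of its fiber, or more. In the lemma, $E\to B$ is either a Riemannian product $B\times X$, or a Riemannian submersion of closed manifolds with totally geodesic fibers isometric to $X$. In both cases, horizontal lifts of curves in $B$ define isometries between the fibers.

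\begin{lemma}\label{lebundle}
For every closed Riemannian manifold $B$ there is a constant $C_B\ge0$ such that the following holds. Let $(E,g_E)\to B$ be as above, with fiber $(X^d,g_X)$. Suppose that $R_E\ge R_X-C_1$, where $C_1\ge0$. Suppose also that, for some $\eta\in(0,1)$,
\[
\eta\,Q_{g_X}(v)\ge(C_1+C_B)\Vert v\Vert^2
\]
for all test functions on $X$. Then $\nu(g_E)\ge\nu(g_X)+\frac d2\ln(1-\eta)$.
\end{lemma}

\begin{proof}
Let $b=\dim B$. Embed $B$ isometrically in a Euclidean space, and let $C_B$ be the maximum of the squared length of its mean curvature vector. After scaling, Brendle's Log Sobolev inequality for closed submanifolds \cite{B} gives
\be\label{base}
\tau\int_B(4|\nabla w|^2+C_Bw^2)\ge\int_Bw^2\ln w^2+b+\frac b2\ln(4\pi\tau)
\ee
whenever $\Vert w\Vert=1$ and $\tau>0$. If $b=0$, this is trivially true with $C_B=0$.

Let $v$ be a normalized test function on $E$. Let $v_y$ be its restriction to the fiber over $y$, and put $w(y)=\Vert v_y\Vert$. Horizontal lifts preserve the volume element of the fibers. So, by the Cauchy-Schwarz inequality, $|\nabla w|^2$ is at most the fiber integral of the squared horizontal gradient of $v$. Thus
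\begin{align*}
Q_{g_E}(v)&\ge\int_B(4|\nabla w|^2-C_1w^2)+\int_BQ_{g_X}(v_y)\,dy\\
&\ge\int_B(4|\nabla w|^2+C_Bw^2)+(1-\eta)\int_BQ_{g_X}(v_y)\,dy .
\end{align*}
By (\ref{lsi}) on each fiber,
\[
(1-\eta)\tau\int_BQ_{g_X}(v_y)\,dy\ge\int_Ev^2\ln v^2-\int_Bw^2\ln w^2+\nu(g_X)+d+\frac d2\ln\big(4\pi(1-\eta)\tau\big).
\]
Adding (\ref{base}) proves the lemma.
\end{proof}

The last lemma passes from local to global bounds. A partition of unity causes one error in the energy and another in the logarithmic term. We make the second one small by cutting where the test function has little mass.

\begin{lemma}\label{leloc}
Let $(N^n,g)$ be a Riemannian manifold and $t:N\to\R$ a Lipschitz function. Let $c>0$, and let $K\ge2$ be an integer with $cK^2>\pi^2$. Suppose that for every open interval $J$ of length $2K^2$, the set $U_J=t^{-1}(J)$, if nonempty, satisfies
\be\label{lochyp}
\nu(U_J,g)\ge\kappa\qquad\text{and}\qquad Q(v)\ge c\int|\nabla t|^2v^2\,dg
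\ee
for all test functions $v$ on $U_J$. Then
\[
\nu(N,g)\ge\kappa+\frac n2\ln\Big(1-\frac{\pi^2}{cK^2}\Big)-\frac{\ln2}{K}.
\]
\end{lemma}

\begin{proof}
Let $v$ be a normalized test function on $N$. The $K$ sets
\[
t^{-1}\Big(\bigcup_{j\in\mathbb Z}\big[jK^2+iK,\ jK^2+(i+1)K\big)\Big),\qquad i=0,\dots,K-1,
\]
form a partition of $N$. So one of them, say $Z$, satisfies $\int_Zv^2dg\le1/K$. After adding a constant to $t$, we may assume that it is the one with $i=0$.

Let $\chi(s)$ be equal to $\sin\frac{\pi s}{2K}$ on $[0,K]$, to $1$ on $[K,K^2]$, to $\cos\frac{\pi(s-K^2)}{2K}$ on $[K^2,K^2+K]$, and to $0$ elsewhere. Put $\chi_j=\chi(t-jK^2)$ and $v_j=\chi_jv$. Then
\[
\sum_j\chi_j^2=1,\qquad 4\sum_j|\nabla\chi_j|^2\le\frac{\pi^2}{K^2}|\nabla t|^2,
\]
and each $v_j$ is a test function on some $U_J$. With $\eta=\pi^2/(cK^2)$, the second condition in (\ref{lochyp}) gives
\be\label{ims}
Q(v)=\sum_jQ(v_j)-4\int\sum_j|\nabla\chi_j|^2v^2\,dg\ge(1-\eta)\sum_jQ(v_j).
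\ee

The function $\sum_j\chi_j^2\ln\chi_j^2$ vanishes outside $Z$, and it is at least $-\ln2$ on $Z$. Since $\Vert v_j\Vert\le1$,
\[
\sum_j\int v_j^2\ln\frac{v_j^2}{\Vert v_j\Vert^2}\,dg\ge\sum_j\int v_j^2\ln v_j^2\,dg\ge\int v^2\ln v^2\,dg-\frac{\ln2}{K}.
\]
Now apply (\ref{lsi}) to each nonzero $v_j$ with the parameter $(1-\eta)\tau$, sum over $j$, and use (\ref{ims}).
\end{proof}

\medskip
{\bf Proof of Theorem \ref{thmain} (a).}

We may assume $\nu(g)>-\infty$. Put $p=n-k-1\ge2$. Let $\Sigma$ be the surgery sphere and $h$ its induced metric. After an isotopy, we may assume that the framed tube used in the surgery is given by the normal exponential map and an orthonormal framing. We identify it with $U=\Sigma\times\{y\in\R^{p+1}:|y|<r_0\}$, where $r_0$ is small, and write $r=|y|$.

\medskip
{\it Step 1.} Making the metric a product near $\Sigma$.

Since $\nu(g)>-\infty$, we have $Q_g(v)>0$ for all $v\ne0$. So the first eigenvalue of $-4\Delta+R$ is positive. As $R$ is bounded, $Q_g(v)$ dominates a positive multiple of $\int_M(|\nabla v|^2+v^2)dg$. The normal discs have dimension at least three, so Hardy's inequality holds on each of them. Hence, for some $c_0>0$,
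\be\label{hardy}
Q_g(v)\ge c_0\int_U\Big(|\nabla v|^2+\frac{v^2}{r^2}\Big)dg .
\ee

The product metric $g_P=h+dy^2$ agrees with $g$ at the points of $\Sigma$. Let $\phi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $r_1$, put
\[
\tilde g=g_P+\phi(r/r_1)(g-g_P)
\]
on $U$, and $\tilde g=g$ elsewhere. The tensor $\tilde g-g$ is supported in $\{r\le2r_1\}$. It is $O(r_1)$, its first derivatives are $O(1)$, and its second derivatives are $O(1/r_1)$. So (\ref{close}) holds with $\rho=r$ and $\eta=O(r_1)$. By Lemma \ref{lestab}, we can fix $r_1$ such that
\be\label{flatten}
\nu(\tilde g)\ge\nu(g)-\e,\qquad \tilde g=h+dr^2+r^2g_S\quad\text{on }\{r<r_1\}.
\ee

Since $\nu(\tilde g)>-\infty$, the inequality (\ref{hardy}) holds for $\tilde g$ too, with some constant $c_1>0$. Put $c=\min\{c_1,1/4\}$. Fix $K$ so large that the total loss in Lemma \ref{leloc} is at most $\e$, and write $\ell=2K^2$.

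\medskip
{\it Step 2.} Constructing the neck.

Let $\alpha:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $0\le\alpha'\le2$. For $T\ge8$ and $\delta>0$, put
\[
a(t)=\alpha(t/T),\qquad\psi(t)=\delta\exp\int_0^ta(s)\,ds,\qquad g_\psi=\psi^2(dt^2+g_S).
\]
This is a metric on $\R\times S^p$. For $t\le0$ it is a round cylinder of radius $\delta$. For $t\ge T$ it is the flat metric $dr^2+r^2g_S$, where $r=\psi(t)$. Its scalar curvature is
\be\label{Rneck}
R=\psi^{-2}\big(p(p-1)(1-a^2)-2pa'\big).
\ee
Write $v=\psi^{-(p-1)/2}z$. Then $v^2\psi^{-2}dg_\psi=z^2dt\,dg_S$, and
\[
|\nabla v|^2dg_\psi=\Big(\big(z_t-\tfrac{p-1}2az\big)^2+|\nabla^Sz|^2\Big)dt\,dg_S .
\]
An integration by parts gives
\be\label{Qneck}
Q_{g_\psi}(v)=\int\Big(4z_t^2+4|\nabla^Sz|^2+\big((p-1)(p-a^2)-2a'\big)z^2\Big)dt\,dg_S .
\ee
Since $(p-1)(p-a^2)\ge1$ and $a'\le1/4$, we obtain
\be\label{neckhardy}
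Q_{g_\psi}(v)\ge\frac12\int\frac{v^2}{\psi^2}\,dg_\psi .
\ee

We claim that $T$ can be fixed so that, for every $\delta$ and every open interval $J$ of length $\ell$,
\be\label{necknu}
\nu(J\times S^p,g_\psi)\ge\Lambda-\e .
\ee
Pick $t_0\in J$ and put
\[
a_0=\max\{a(t_0),1/T\},\qquad\psi_0(t)=\psi(t_0)e^{a_0(t-t_0)}.
\]
With the radial coordinate $\psi_0/a_0$, the metric $g_{\psi_0}=\psi_0^2(dt^2+g_S)$ is the cone $g_{a_0}$. Hence $\nu(g_{\psi_0})\ge\Lambda$ by Lemma \ref{lecone}. Formula (\ref{Qneck}), with the constant $a_0$ in place of $a$, shows that $g_{\psi_0}$ satisfies (\ref{coercive}) with $\rho=\psi_0$ and a constant depending only on $p$. On $J$ we have
\[
|a-a_0|\le\frac{2\ell+1}{T},\qquad\Big|\ln\frac{\psi}{\psi_0}\Big|\le\frac{\ell(2\ell+1)}{T},\qquad|a'|\le\frac2T .
\]
Also $\omega=(p+1)\ln(\psi/\psi_0)$, so $\psi_0|\nabla\omega|=(p+1)|a-a_0|$. Together with (\ref{Rneck}), these bounds show that the pair $g_{\psi_0},g_\psi$ satisfies (\ref{close}) on $J\times S^p$ with $\eta=C(p,\ell)/T$. The claim follows from Lemma \ref{lestab}.

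\medskip
{\it Step 3.} Pasting the pieces.

Now $\ell$ and $T$ are fixed, and only $\delta$ is free. Note that
\be\label{psismall}
\sup_{t\le T+\ell}\psi(t)\le\delta e^{T+\ell}\to0\qquad\text{as }\delta\to0 .
\ee
Fix a metric $h_D$ on the disc $D^{k+1}$ which is the product of $h$ and an interval near $\partial D^{k+1}=\Sigma$. Take $\delta$ so small that $\psi(T+\ell)<r_1$. Then $M'$ is the union of the following three pieces, and we define $g'$ on each of them:
\[
\begin{array}{ll}
M-\{r<\psi(T+\ell)\},&\qquad g'=\tilde g;\\[3pt]
\Sigma\times[-\ell,T+\ell]\times S^p,&\qquad g'=h+g_\psi;\\[3pt]
D^{k+1}\times S^p,&\qquad g'=h_D+\delta^2g_S .
\end{array}
\]
By (\ref{flatten}) and the form of $g_\psi$ near its two ends, $g'$ is smooth.

Extend $t$ to $M'$ by the constant $T+\ell$ on the first piece and by $-\ell$ on the third. Then $t$ is Lipschitz. We have $|\nabla t|=1/\psi$ on the second piece and $\nabla t=0$ on the other two.

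\medskip
{\it Step 4.} Estimating $\nu(g')$.

We check (\ref{lochyp}) for small $\delta$. An open interval $J$ of length $\ell$ falls under one of three cases.

(i) $J\subset[T,\infty)$. Then $U_J$ is isometric to an open subset of $(M,\tilde g)$, and $|\nabla t|=1/r$ wherever $\nabla t\ne0$. By Step 1, (\ref{lochyp}) holds with $\kappa=\nu(g)-\e$.

(ii) $J\subset(-\ell,T+\ell)$. Then $U_J$ is the product of the fixed closed manifold $(\Sigma,h)$ with $(J\times S^p,g_\psi)$. By (\ref{neckhardy}) and (\ref{psismall}), the bottom of the spectrum of $-4\Delta+R$ on the second factor tends to infinity as $\delta\to0$, uniformly in $J$. So Lemma \ref{lebundle} and (\ref{necknu}) give $\nu(U_J,g')\ge\Lambda-2\e$ for small $\delta$. Also, for small $\delta$,
\[
Q_{g'}(v)\ge\int\Big(\frac1{2\psi^2}-\max|R_h|\Big)v^2\,dg'\ge\frac14\int|\nabla t|^2v^2\,dg' .
\]

(iii) $J\subset(-\infty,0]$. Let $B$ be the double of $(D^{k+1},h_D)$, a closed Riemannian manifold independent of $\delta$. The set $\{t<0\}$ is the product of $(S^p,\delta^2g_S)$ with the disc extended by a collar of length $\delta\ell$. For small $\delta$, it is therefore isometric to an open subset of $B\times(S^p,\delta^2g_S)$. The sphere factor has scalar curvature $p(p-1)\delta^{-2}$. By Lemmas \ref{lebundle} and \ref{leein},
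\[
\nu(U_J,g')\ge\ln\Theta_p-\e\ge\Lambda-\e
\]
for small $\delta$. Moreover $R_{g'}\ge\delta^{-2}\ge|\nabla t|^2$ on $U_J$ for small $\delta$.

Lemma \ref{leloc} and the choice of $K$ now yield
\[
\nu(M',g')\ge\min\{\nu(g),\Lambda\}-3\e .
\]
Since $\e$ was arbitrary, part (a) is proved. \qed

\section{Proof of Theorem \ref{thmain} (b), the universal bound}

We quote three results from differential topology. In each of them $n\ge5$.

\medskip
(T1) (Gromov and Lawson \cite{GL}, proofs of Theorems B and C.) Let $M^n$ be closed and simply connected, and let $N^n$ be closed and nonempty. Suppose that $M$ is spin and is spin bordant to $N$, or that $M$ is not spin and is oriented bordant to $N$. Then $M$ is obtained from $N$ by finitely many surgeries of codimension at least three.

\medskip
(T2) (Stolz \cite{S}; see also Kreck and Stolz \cite{KS}.) A closed spin $n$-manifold with vanishing $\alpha$ invariant is spin bordant to the total space of a bundle over a closed manifold, with fiber $\HP^2$ and structure group the isometry group $PSp(3)$.

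\medskip
(T3) (F\"uhring \cite{F}.) A closed oriented $n$-manifold is oriented bordant to the total space of a bundle over a closed manifold, with fiber $\CP^2$ and structure group acting by isometries of the Fubini-Study metric.

\medskip
The total spaces may be disconnected. What matters for us is that the fibers do not depend on $n$.

\begin{lemma}\label{letotal}
Let $E\to B$ be a bundle over a closed manifold, with closed fiber $(X,g_X)$ and compact structure group acting by isometries. If $g_X$ has positive scalar curvature, then $\nu(E)\ge\nu(X,g_X)$.
\end{lemma}

\begin{proof}
Choose a metric on $B$ and a connection. For $\delta>0$, they determine a metric $g_\delta$ on $E$ for which $E\to B$ is a Riemannian submersion with totally geodesic fibers isometric to $(X,\delta^2g_X)$. Its scalar curvature is
\[
\delta^{-2}R_{g_X}+R_B-\delta^2|\mathcal A|^2,
\]
where $\mathcal A$ is the O'Neill tensor of $g_1$; see \cite[9.59 and 9.70]{Be}. So for $\delta\le1$, the constant $C_1$ of Lemma \ref{lebundle} can be taken independent of $\delta$. On the fiber, $Q(v)\ge\delta^{-2}(\min R_{g_X})\Vert v\Vert^2$. Thus Lemma \ref{lebundle} applies with $\eta=O(\delta^2)$. Let $\delta\to0$.
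\end{proof}

\medskip
{\bf Proof of Theorem \ref{thmain} (b).}

Suppose first that $\nu(M,g)>-\infty$ for some $g$. Then $Q_g$ is positive definite. Since $\frac{4(n-1)}{n-2}>4$, the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta+R$ has a positive first eigenvalue. Its first eigenfunction gives a conformal metric of positive scalar curvature. This proves the first assertion.

Now suppose that $M$ admits positive scalar curvature. If $M$ is spin, its $\alpha$ invariant vanishes \cite{H}, and we take the $\HP^2$ bundle $E$ from (T2). If $M$ is not spin, we take the $\CP^2$ bundle $E$ from (T3). If the bordism class is zero, we may use $E=S^n$ instead. In all cases, Lemmas \ref{letotal} and \ref{leein} give
\[
\nu(E)\ge\ln\frac9{2e^2}.
\]
By (T1), $M$ is obtained from $E$ by finitely many surgeries of codimension at least three. Applying part (a) to each of them, we find
\[
\nu(M)\ge\min\{\nu(E),\Lambda\}\ge\ln\frac9{2e^2}=-0.495\ldots .
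\]
\qed

\medskip
{\it Remark.} By Lemma \ref{letotal}, $\nu(S^2\times S^2)\ge\ln(2/e)$. Also, (\ref{lsi}) shows that $\nu$ of a disjoint union is the minimum over its components. So in dimension four, the same bound holds for all connected sums of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$.

\section{The Yamabe invariant and singularities of the Ricci flow}

We now give two applications of Theorem \ref{thmain}. The first concerns the following invariant.

\begin{definition}
Let $(M,g)$ be closed and connected, of dimension $n\ge3$. Its Yamabe constant is
\[
Y(M,g)=\inf\Big\{\int_M\Big(\frac{4(n-1)}{n-2}|\nabla u|^2+Ru^2\Big)dg\ \Big|\ u\in C^\infty(M),\ u>0,\ \int_Mu^{\frac{2n}{n-2}}dg=1\Big\}.
\]
The Yamabe invariant of $M$ is $\sigma(M)=\sup_gY(M,g)$.
\end{definition}

It is classical that Log Sobolev inequalities at all scales imply a Sobolev inequality, by cutting a function into pieces according to its size; see \cite{BCLS}. We need a version which loses only a factor $1-O(1/n)$. We obtain it by cutting with a Gaussian in $\ln u$, of width comparable to $\sqrt n$.

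\begin{lemma}\label{lesob}
Let $(M,g)$ be as above, and put $\beta=4/(n-2)$. If $\nu=\nu(g)>-\infty$, then
\[
Y(M,g)\ge2\pi e\,n\,\exp\Big(\frac{2\nu-3-\beta}{n}\Big).
\]
\end{lemma}

\begin{proof}
Note that $2+\beta=n\beta/2=2n/(n-2)$ and $4+\beta=4(n-1)/(n-2)$. Let $u>0$ be smooth, with $\int u^{2+\beta}dg=1$. For $s\in\R$, put
\[
\gamma(y)=\sqrt{\frac\beta{2\pi}}\,e^{-\beta y^2/2},\qquad y=\ln u-s,\qquad v_s=u\sqrt{\gamma(y)} .
\]
Then $\nabla v_s=(1-\beta y/2)\sqrt{\gamma(y)}\,\nabla u$. Since $\gamma$ has mean $0$ and variance $1/\beta$,
\be\label{avg}
\int_\R Q(v_s)\,ds=\int_M\big((4+\beta)|\nabla u|^2+Ru^2\big)dg .
\ee

Completing the square, we see that
\be\label{shift}
e^{\beta s}v_s^2=e^{\beta/2}u^{2+\beta}\gamma(y+1).
\ee
Hence $\Vert v_s\Vert^2\le e^{-\beta s+\beta/2}\gamma(0)$, and therefore
\[
\ln\frac{v_s^2}{\Vert v_s\Vert^2}\ge2y-\frac\beta2y^2-\frac\beta2+(2+\beta)s .
\]
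Let $\lambda>0$. Apply (\ref{lsi}) to $v_s$ with $\tau^{-1}=\lambda e^{\beta s}$. The term $-\frac n2\beta s$ coming from $\frac n2\ln\tau$ cancels $(2+\beta)s$. Using (\ref{shift}) again, we get
\[
Q(v_s)\ge\lambda e^{\beta/2}\int_Mu^{2+\beta}\gamma(y+1)\Big(2y-\frac\beta2y^2-\frac\beta2+\nu+n+\frac n2\ln\frac{4\pi}\lambda\Big)dg .
\]
For the density $\gamma(y+1)$, the mean of $y$ is $-1$ and the mean of $y^2$ is $1+1/\beta$. Integration in $s$ thus gives
\[
\int_\R Q(v_s)\,ds\ge\lambda e^{\beta/2}\Big(\nu+n+\frac n2\ln\frac{4\pi}\lambda-\frac52-\beta\Big).
\]
Choose $\lambda=4\pi e\exp\big((2\nu-5-2\beta)/n\big)$. The bracket then equals $n/2$, and the right hand side equals $2\pi e\,n\exp\big((2\nu-3-\beta)/n\big)$. By (\ref{avg}), the lemma follows.
\end{proof}

\begin{theorem}\label{thyam}
Let $M$ be a closed, simply connected manifold of dimension $n\ge5$ which admits positive scalar curvature. Then
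\[
2\pi e\,n\,e^{-\frac{16}{3n}}\le\sigma(M)\le\sigma(S^n)<2\pi e\,n .
\]
In particular, (\ref{introyam}) holds, and $\sigma(M)\ge\big(1-\frac{16}{3n}\big)\sigma(S^n)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thmain} (b), $M$ has a metric with $\nu>-1/2$. Since $\beta\le4/3$, we have $2\nu-3-\beta>-16/3$. The first inequality now follows from Lemma \ref{lesob}. The second is due to Aubin \cite{A}. For the third, Lemma \ref{leein} gives
\[
\sigma(S^n)=n(n-1)\mathrm{Vol}(S^n)^{2/n}=2\pi e\,n\,\Theta_n^{2/n}<2\pi e\,n .
\]
The last assertions follow from $e^{-x}\ge1-x$ and $32\pi e/3<92$.
\end{proof}

The second application concerns the Ricci flow $g(t)$ on a closed manifold $M$. By a blow-up limit we mean a complete, smooth, pointed Cheeger-Gromov limit of manifolds $(M,c_ig(t_i),x_i)$ with $c_i\to\infty$. We call a manifold ALE with group $\Gamma$ if the blow-downs of one of its ends converge in $C^2_{loc}$ to the flat cone $(\R^n-\{0\})/\Gamma$.

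\begin{corollary}
Let $M$ be as in Theorem \ref{thyam}. There is a metric $g_0$ on $M$ such that every blow-up limit $(N,g_N)$ of the Ricci flow starting at $g_0$ has the following properties.

(a). $\nu(g_N)>-1/2$.

(b). $N$ is not ALE with a nontrivial group.

(c). If $N$ is a gradient shrinking soliton, then it is simply connected and its Gaussian density exceeds $0.6$.
\end{corollary}

\begin{proof}
Take $g_0$ with $\nu(g_0)>-1/2$. By Perelman's monotonicity formula \cite{P}, $\nu(g(t))\ge\nu(g_0)$. A test function on $N$ can be transplanted to the approximating manifolds. So a lower bound for $\nu$ passes to the limit, and (a) follows.

If $N$ is ALE with group $\Gamma$, the same argument gives $\nu>-1/2$ on the flat cone. The Gaussian centered at the vertex, cut off near the vertex and near infinity, shows that $\nu\le-\ln|\Gamma|$ there. Since $\ln2>1/2$, the group is trivial.

If $N$ is a gradient shrinking soliton, its Gaussian density is $e^{\nu(g_N)}>e^{-1/2}>0.6$ by \cite[Theorem 1.1]{LW}. Its fundamental group is finite \cite{W}. The density is a weighted volume, so the universal cover has density $|\pi_1(N)|\,e^{\nu(g_N)}$. This is at most $1$, because $\nu\le0$ for every metric. Hence $|\pi_1(N)|<2$.
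\end{proof}

\end{document}
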